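\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\biboptions{numbers,sort&compress}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{frontmatter}

\title{Unfolding of nilpotent cusps and a quartic lower bound
for the number of zeros of Abelian integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the weak Hilbert's 16th problem, which asks how many
zeros an Abelian integral can have when a Hamiltonian system of degree $n$ is
perturbed by polynomials of degree $m$. We evaluate such an integral for a
Hamiltonian with nilpotent cusps by a sequence of weighted scalings, and then
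unfold the cusps. This gives at least $c\,n^3(n+m)$ simple zeros on a single
period annulus, for all large $n$ and all $m\ge2$, where $c>0$ is an absolute
constant. For $m=n$, the order of the lower bound is raised from
$n^2(\log n)^2$ to $n^4$. The order $n^4$ is attained even when the
perturbation consists of the one monomial $xy$.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Many of the known limit cycles of planar polynomial systems are obtained by
perturbing a Hamiltonian system. Consider
\begin{equation}\label{E1}
\dot x=-H_y(x,y)+\mu P(x,y),\qquad \dot y=H_x(x,y)+\mu Q(x,y),
\end{equation}
where $H$, $P$ and $Q$ are real polynomials with $\deg H\le n+1$ and
$\deg P,\deg Q\le m$, and $|\mu|$ is small. A period annulus of $H$ is a
continuous family of ovals $\Gamma_h\subset\{H=h\}$ which contain no critical
points. Let $\Omega_h$ be the region bounded by $\Gamma_h$. The Abelian
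integral of system \eqref{E1} on this annulus is
\begin{equation}\label{E2}
I(h)=\oint_{\partial\Omega_h}P\,{\rm d}y-Q\,{\rm d}x
=\iint_{\Omega_h}(P_x+Q_y)\,{\rm d}x\,{\rm d}y .
\end{equation}
By the Poincar\'e-Pontryagin theorem, each simple zero of $I$ yields a
hyperbolic limit cycle near the corresponding oval for small $\mu\ne0$, see
\cite{CLT}. The weak, or infinitesimal, Hilbert's 16th problem of Arnold
\cite{Arnold} is to estimate the number of isolated zeros of $I$ in terms of
$n$ and $m$. We denote by $Z(n,m)$ the maximal number of such zeros on one
period annulus. A lower bound for $Z(n,m)$ is also a lower bound for the total
number over all annuli.

Let us first review the upper bounds. Varchenko \cite{Varchenko} and
Khovanskii \cite{Khovanskii} proved that $Z(n,m)$ is finite. Binyamini,
Novikov and Yakovenko \cite{BNY} obtained a double exponential bound, and
Binyamini and Dor \cite{BD} gave an explicit bound which is linear in $m$.
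A polynomial bound is presented in the recent preprint \cite{Poly}. Sharp
results are available in low degree, see for example \cite{HI,Gavrilov} for
$n=m=2$.

In the other direction, Ilyashenko \cite{Ilyashenko} showed that
$Z(n,n)\ge\frac12n(n+1)-1$. Qin and Sun \cite{QS} produced a number of zeros
of order $n^2(\log n)^2$, distributed over many annuli of a Hamiltonian built
from Chebyshev polynomials. This is the largest lower bound for Abelian
integrals with $m=n$ that we know of in the literature. For general polynomial
systems more is known. The classical bound of order $n^2\log n$ on the number
of limit cycles \cite{CL} was improved to the order $n^{2.221}$ by Liu, Qin
and Sun \cite{LQS}, and to the order $n^4$ by Lundberg \cite{Lundberg}.
However, Lundberg perturbs a Hamiltonian field multiplied by a nonconstant
positive polynomial. His Melnikov function is the integral of a rational
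form, and its oscillation comes from the residue at a pole which moves with
$h$. The form in \eqref{E2} has no such pole, so that result does not apply
to $Z(n,m)$.

The purpose of this paper is to show that the quartic growth already occurs
for Abelian integrals. Our method has some resemblance to the approach of Chen, Li, Tian
and Yu \cite{CLTY} to switching systems with nilpotent points. They build
centers out of cusps, unfold the nilpotent points by an $\varepsilon^2$-term,
and use a weighted scaling to treat perturbations of different orders
together. We work on a whole period annulus. The integral is
first computed for a degenerate Hamiltonian $u^3+V(t)$, and each order of the
scaling parameter contributes a separate group of zeros. An
$\varepsilon^2$-term is then added. We choose it so that the cusps disappear,
as De Maesschalck and Torregrosa \cite{DT} did in their study of critical
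periods, and all the zeros then lie on one annulus.

Two further ideas are due to Lundberg \cite{Lundberg}. One is to evaluate a
high power at a complex root which moves through geometrically separated
scales. The other is to lower the degree by working near the curve $y=x^\ell$.
The new ingredients are the use of a moving branch point in place of a pole,
the cancellation of the remaining part of the integral at all scales by one
set of linear conditions, and a change of variables which turns a rational
Hamiltonian into a polynomial one.

The paper is arranged as follows. In Section 2 we reduce the problem to
Hamiltonians of bounded degree in one variable and state our two theorems.
Section 3 develops the scaling and unfolding method. The theorems are proved
in Sections 4 and 5, and Section 6 lists some remaining questions.

\section{Reduction of system \eqref{E1} and the main results}

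We say that a function \emph{alternates} at $h_0<h_1<\cdots<h_L$ if its values
at these points are nonzero and consecutive values have opposite signs. This
property consists of finitely many strict inequalities. Hence, if a pointwise
limit alternates at these points, so do the functions close enough to the
limit.

The following proposition adapts the shearing argument of
\cite[Lemma 6]{Lundberg}.

\begin{proposition}\label{P21}
Let $H_0(x,v)$ and $f(x,v)$ be real polynomials with
$$
\deg_xH_0\le d_1,\quad \deg_vH_0\le6,\quad \deg_xf\le d_2,\quad \deg_vf\le2 .
$$
Suppose that, on a period annulus of $H_0$, the function
$\iint_{\Omega_h}f\,{\rm d}x\,{\rm d}v$ alternates at $h_0<\cdots<h_L$. Then,
for every integer $\ell\ge2$, there are polynomials $H$ and $Q$ with
$$
\deg H\le \frac{d_1}{\ell}+7\ell,\qquad \deg Q\le\frac{d_2}{\ell}+3\ell,
$$
such that the integral \eqref{E2} with $P=0$ has at least $L$ simple zeros on
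one period annulus. If $f=x$, we can take $Q=xy$.
\end{proposition}

\begin{proof}
Let $\delta>0$. For a polynomial $g(x,v)$, define $g^\sharp(x,y)$ by the
replacement
$$
x^{i+\ell j}v^b\ \longmapsto\ x^iy^j\Big(\frac{y-x^\ell}{\delta}\Big)^b,
\qquad 0\le i<\ell .
$$
Then $\deg g^\sharp\le(\deg_xg)/\ell+\ell-1+\ell\deg_vg$. Thus
$H=H_0^\sharp$ and $Q=\int_0^yf^\sharp\,{\rm d}y$ satisfy the degree bounds.

The map $\Psi(x,v)=(x,x^\ell+\delta v)$ is a diffeomorphism of the plane with
Jacobian $\delta$. The function $g^\sharp\circ\Psi$ is a polynomial in
$(x,v,\delta)$ which equals $g$ at $\delta=0$. The ovals of $H_0$ with
$h_0\le h\le h_L$ fill a compact set without critical points. By the implicit
function theorem, for small $\delta$ they persist as ovals of one period
annulus of $H\circ\Psi$, and they depend continuously on $\delta$. Their
images under $\Psi$ are ovals of $H$, for which
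$$
\lim_{\delta\to0}\delta^{-1}I(h)=\iint_{\Omega_h}f\,{\rm d}x\,{\rm d}v .
$$
We fix $\delta$ so that $I$ alternates at $h_0,\dots,h_L$.

Let $\mathcal A(h)>0$ be the area enclosed by the oval of $H$. By Sard's
theorem, $I/\mathcal A$ has regular values $c$ arbitrarily close to $0$.
Replacing $Q$ by $Q-cy$ changes $I$ into $I-c\mathcal A$. For small $c$ this
function still alternates, and all its zeros are simple. If $f=x$, then
$Q-cy=(x-c)y$, which becomes $xy$ after a translation of $x$.
\end{proof}

Our first result concerns perturbations whose degree is at least that of the
Hamiltonian system.

\begin{theorem}\label{T22}
There is an integer $n_0$ such that, for all $m\ge n\ge n_0$, some system
\eqref{E1} has an Abelian integral with at least
$$
\frac1{40}\Big\lfloor\frac n{70}\Big\rfloor^3\Big\lfloor\frac m5\Big\rfloor
$$
simple zeros on one period annulus.
\end{theorem}

The second result shows that a fixed quadratic perturbation suffices for the
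order $n^4$.

\begin{theorem}\label{T23}
For every $n\ge n_0$ there is a real polynomial $H$ of degree at most $n$ such
that the Abelian integral of
\begin{equation}\label{E3}
\dot x=-H_y,\qquad \dot y=H_x+\mu\,xy
\end{equation}
has at least $\frac1{40}\lfloor n/70\rfloor^4$ simple zeros on one period
annulus. Hence, for small $\mu\neq0$, system \eqref{E3} has at least this
number of nested hyperbolic limit cycles.
\end{theorem}

Together, the two theorems give an absolute constant $c>0$ such that
$$
Z(n,m)\ge c\,n^3(n+m)\qquad\text{for all } n\ge n_0,\ m\ge2 .
$$

\begin{remark}
The condition $m\ge2$ is necessary, since for $m=1$ the integral \eqref{E2} is
a constant multiple of the area of $\Omega_h$. For system \eqref{E3}, $I(h)$
vanishes exactly when the centroid of $\Omega_h$ lies on the $y$-axis. So the
centroid curve, which was used in \cite{HI} for the quadratic case, can cross
a straight line a number of times of order $n^4$.
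\end{remark}

\section{The scaling and unfolding method}

Consider the Hamiltonian $u^3+V(t)$, where $V$ is a real rational function.
Its singular points are the points with $u=V'(t)=0$, and they are nilpotent
cusps when $V''(t)\ne0$. Its level curves are the graphs
$u=\sqrt[3]{h-V(t)}$. Throughout, $\sqrt[3]{\,\cdot\,}$ is the real cube root
of a real number, while the exponents $\pm\frac13$ denote principal branches.
We study the integral
\begin{equation}\label{E4}
J(h)=\int_{-1}^1p(t)\,w(t)\sqrt[3]{h-V(t)}\;{\rm d}t,\qquad
w(t)=\sqrt{\frac{1+t}{1-t}},
\end{equation}
where $p$ is a real polynomial. The weight $w$ will arise when the level
curves are closed into ovals. It is positive and integrable on $(-1,1)$,
holomorphic in $|t|<1$, and satisfies $w(0)=1$.

\subsection{The integral at each scale}

Fix integers $N\ge1$ and $D\ge3$. For small $\lambda>0$, let
\begin{equation}\label{E5}
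a_j=\lambda^{2j},\qquad
V(t)=\frac1t+\sum_{j=1}^N\frac{\lambda^j}{t\,(a_j-t)} .
\end{equation}
The poles $0,a_1,\dots,a_N$ are simple, so the integral \eqref{E4} converges.
For $1\le k\le N$ we introduce the scaling
\begin{equation}\label{E6}
t=\lambda^{2k}\tau,\qquad h=\frac{\lambda^{-3k}}{z},\qquad 2\le z\le4 .
\end{equation}
In $\lambda^{3k}V(\lambda^{2k}\tau)$ the term $j=k$ equals $1/(\tau(1-\tau))$.
The term with index $j\ne k$ is $O(\lambda^{|j-k|})$, and the term coming from
$1/t$ is $O(\lambda^k)$. Thus, writing $G(t)=1-V(t)/h$, we have
\begin{equation}\label{E7}
\lim_{\lambda\to0}G(a_k\tau)=g(\tau):=1-\frac z{\tau(1-\tau)}
=\frac{(\tau-\tau_+)(\tau-\tau_-)}{\tau(\tau-1)}
\end{equation}
locally uniformly for $\tau\in\mathbb C\setminus\{0,1\}$, where
\begin{equation}\label{E8}
\tau_\pm=\tfrac12\pm i\sqrt{z-\tfrac14}=\sqrt z\,e^{\pm i\varphi(z)},\qquad
\varphi(z)=\arccos\frac1{2\sqrt z}.
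\end{equation}
The limit does not depend on $k$. Hence the same complex branch point
$\tau_+$ appears at each of the $N$ scales.

The next lemma allows us to move the path of integration away from the poles
of the larger scales. Put $\alpha=1-i\sqrt3$, so that
\begin{equation}\label{E9}
\Re\alpha=1,\qquad \Re\big(\alpha e^{-i\pi/3}\big)=-1 .
\end{equation}

\begin{lemma}\label{L31}
Let $h$ be given by \eqref{E6}, and let $\lambda$ be small. Then $G^{1/3}$ is
holomorphic in the region $\Im t>0$, $|t|>4a_k$. At real points $t$ with
$|t|\ge4a_k$, other than the poles, its boundary values satisfy
\begin{equation}\label{E10}
\Re\big(\alpha\,G(t)^{1/3}\big)=\sqrt[3]{G(t)} .
\end{equation}
\end{lemma}

\begin{proof}
We claim that $\Im G(t)<0$ at every point of the region where
$\Re G(t)\le0$. By partial fractions, $V=V_1+V_2$, where
$$
V_1=\sum_{j=1}^{k-1}\frac{\lambda^{-j}}{a_j-t},\qquad
V_2=\frac1t\sum_{j=0}^{k-1}\lambda^{-j}
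+\sum_{j=k}^N\frac{\lambda^j}{t\,(a_j-t)} .
$$
For $|t|\ge4a_k$ we have
$|V_2|\le\lambda^{-3k}\big(\frac1{12}+O(\lambda)\big)\le h/2$.
If $\Re G(t)\le0$, it follows that $\Re V_1(t)\ge h/2$. Hence there is an
index $j<k$ for which
$$
\frac{\lambda^{-j}}{|a_j-t|}\ge\frac h{2N},\qquad\text{and so}\qquad
|a_j-t|\le8N\lambda^{3k-j}\le8N\lambda^3a_j .
$$
Every term of $V_1$ has positive imaginary part, and therefore
$$
\Im V_1(t)\ge\frac{\lambda^{-j}\,\Im t}{|a_j-t|^2}
\ge\frac{h\,\Im t}{16N^2\lambda^3a_j}.
$$
On the other hand, $V_2$ is holomorphic and bounded by $h/2$ on the disc
$|t-a_j|\le a_j/2$. By Cauchy's estimate, $|V_2'|\le2h/a_j$ on
$|t-a_j|\le a_j/4$. Since $V_2$ is real on the real axis, we get
$|\Im V_2(t)|\le2h\,\Im t/a_j$. Thus $\Im V(t)>0$ for small $\lambda$, which
proves the claim.

In particular, $G$ takes no value in $(-\infty,0]$ in the region, so $G^{1/3}$
is holomorphic there. At a boundary point with $G\ge0$, the boundary value is
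$|G|^{1/3}$. At a boundary point with $G<0$, the claim shows that it is
$e^{-i\pi/3}|G|^{1/3}$. Now \eqref{E10} follows from \eqref{E9}.
\end{proof}

Let $C_r$ be the upper semicircle of radius $r$ centered at the origin,
oriented from $-r$ to $r$. For $2\le z\le4$ define
\begin{equation}\label{E11}
\Phi_D(z)=\int_{-4}^4\tau^D\sqrt[3]{g(\tau)}\;{\rm d}\tau
-\Re\Big(\alpha\int_{C_4}\tau^Dg(\tau)^{1/3}\,{\rm d}\tau\Big).
\end{equation}
Note that $|g-1|\le\frac13$ for $|\tau|\ge4$.

\begin{lemma}\label{L32}
For small $\lambda$ there is a real polynomial $p=p_\lambda$ of degree at most
$2D$ such that, for every $1\le k\le N$ and $2\le z\le4$, with $h$ given by
\eqref{E6},
$$
\lim_{\lambda\to0}\ h^{-1/3}a_k^{-D-1}J(h)=\Phi_D(z).
$$
\end{lemma}

\begin{proof}
On the intervals $4a_k\le|t|\le\frac12$ we use \eqref{E10} and apply Cauchy's
theorem to $pwG^{1/3}$ in the upper half of the annulus $4a_k<|t|<\frac12$.
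This is allowed because the singularities on the boundary are
$O(|t-a_j|^{-1/3})$. We obtain $h^{-1/3}J(h)=J_{\rm out}+J_{\rm in}$, where
$$
J_{\rm out}=\Lambda\big(pG^{1/3}\big),\qquad
J_{\rm in}=\int_{-4a_k}^{4a_k}pw\sqrt[3]G\;{\rm d}t
-\Re\Big(\alpha\int_{C_{4a_k}}pwG^{1/3}\,{\rm d}t\Big),
$$
and $\Lambda$ is the real-linear functional
$$
\Lambda(\chi)=\int_{1/2\le|t|\le1}\chi w\,{\rm d}t
+\Re\Big(\alpha\int_{C_{1/2}}\chi w\,{\rm d}t\Big).
$$
Here we have used that, on the paths defining $\Lambda$, the function $V$
tends uniformly to $1/t$ and $G$ tends uniformly to $1$. Note that $\Lambda$
does not depend on $k$.

First we choose $p$. We look for it in the form
$p=t^D(1+q_1t+\cdots+q_Dt^D)$, and impose the $D$ linear conditions
\begin{equation}\label{E12}
\Lambda(pV^j)=0,\qquad j=0,1,\dots,D-1 .
\end{equation}
If $\chi$ is a real polynomial, then $\Lambda(\chi)=\int_{-1}^1\chi w\,{\rm d}t$
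by Cauchy's theorem and \eqref{E9}. Hence, with $i=D-j$, the limit of
\eqref{E12} as $\lambda\to0$ is
$$
\sum_{l=1}^Dq_l\int_{-1}^1t^{i+l}w\,{\rm d}t=-\int_{-1}^1t^iw\,{\rm d}t,
\qquad i=1,\dots,D .
$$
The matrix of this system is the Gram matrix of $t,t^2,\dots,t^D$ for the
weight $w$, so it is invertible. Therefore \eqref{E12} has a unique solution
for small $\lambda$, and this solution stays bounded as $\lambda\to0$.

Next, we expand $G^{1/3}=(1-V/h)^{1/3}$ in the binomial series. By
\eqref{E12}, the first $D$ terms contribute nothing to $J_{\rm out}$. Thus
$J_{\rm out}=O(h^{-D})$, and
$$
a_k^{-D-1}J_{\rm out}=O\big(\lambda^{3kD-2k(D+1)}\big)
=O\big(\lambda^{k(D-2)}\big)\longrightarrow0 .
$$

Finally, we put $t=a_k\tau$ in $J_{\rm in}$. The function
$a_k^{-D}p(a_k\tau)w(a_k\tau)$ tends to $\tau^D$ uniformly on $|\tau|\le4$, and
it is $O(|\tau|^D)$ there. On $C_4$ the convergence \eqref{E7} is uniform. On
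$[-4,4]$ it holds almost everywhere, and \eqref{E5} gives
$$
|G(a_k\tau)|\le\frac{C}{|\tau|}\Big(1+\sum_{j=k}^N\frac1{|\tau-a_j/a_k|}\Big),
$$
with $C$ independent of $\lambda$. So the rescaled integrands on $[-4,4]$ are
bounded in $L^2$, and hence uniformly integrable. By Vitali's theorem,
$a_k^{-D-1}J_{\rm in}$ tends to $\Phi_D(z)$.
\end{proof}

\begin{lemma}\label{L33}
There is an absolute constant $D_0\ge3$ such that, for $D\ge D_0$, the
function $\Phi_D$ changes sign at least $D/40$ times on $[2,4]$.
\end{lemma}

\begin{proof}
Let $r=\frac54$, so that $1<r<\sqrt2\le|\tau_+|\le2$. For $|\tau|\ge4$ we have
$$
g^{1/3}=\Big(1-\frac{\tau_+}\tau\Big)^{1/3}\psi(\tau),\qquad
\psi(\tau)=\Big(1-\frac{\tau_-}\tau\Big)^{1/3}\Big(1-\frac1\tau\Big)^{-1/3}.
$$
The function $\psi$ is holomorphic and nonzero for $|\tau|\ge r$,
$\Im\tau\ge0$. So this formula continues $g^{1/3}$ to that set, cut along the
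radial segment from $re^{i\varphi}$ to $\tau_+$. The continuation is positive
on the real axis.

We deform $C_4$ into the segments $[-4,-r]$ and $[r,4]$, the semicircle $C_r$,
and the two sides of the cut. Since $\Re\alpha=1$, the two segments cancel the
corresponding parts of the first integral in \eqref{E11}. The rest of that
integral, as well as the integral over $C_r$, is $O(r^D)$ uniformly in $z$.

On the cut write $\tau=\rho\tau_+$. The factor $(1-\tau_+/\tau)^{1/3}$ equals
$e^{i\pi/3}(1/\rho-1)^{1/3}$ on the outgoing side, and
$e^{-i\pi/3}(1/\rho-1)^{1/3}$ on the returning side. Therefore
$$
\Phi_D(z)=-\Re\Big(i\sqrt3\,\alpha\,\tau_+^{D+1}
\int_{r/\sqrt z}^1\rho^D\Big(\frac1\rho-1\Big)^{1/3}\psi(\rho\tau_+)\,
{\rm d}\rho\Big)+O(r^D).
$$
As $D\to\infty$, the positive weight $\rho^D(1/\rho-1)^{1/3}$ concentrates at
$\rho=1$. Its integral over $[0,1]$ is the Beta value
$\mathrm B(D+\frac23,\frac43)\sim\Gamma(\frac43)D^{-4/3}$. Hence the integral
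above equals $\Gamma(\frac43)D^{-4/3}(\psi(\tau_+)+o(1))$, uniformly in $z$.
With \eqref{E8} we obtain, again uniformly,
$$
D^{4/3}z^{-(D+1)/2}\,\Phi_D(z)
=R(z)\cos\big((D+1)\varphi(z)+\vartheta(z)\big)+o(1),
$$
where $R>0$ and $\vartheta$ are continuous on $[2,4]$ and independent of $D$.

Now
$$
\varphi(4)-\varphi(2)\ge\frac1{2\sqrt2}-\frac14>\frac1{10}.
$$
So the argument of the cosine passes through at least $D/(10\pi)-O(1)$
consecutive multiples of $\pi$. For large $D$, the function $\Phi_D$
alternates at the points where these multiples are first reached. Since
$10\pi<40$, the lemma follows.
\end{proof}

\subsection{Unfolding of the cusps}

We now remove the poles of $V$ and the cusps, and pass to a polynomial
Hamiltonian.

\begin{proposition}\label{P34}
Let $N\ge1$ and $D\ge D_0$. There are real polynomials $K(t,s)$ and $F(t,s)$
with the following properties.
\begin{enumerate}
\item[\rm(i)] $\deg_tK\le12(N+1)$, $\deg_sK=3$, $\deg_tF\le2D+4(N+1)$ and
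$\deg_sF\le1$.
\item[\rm(ii)] $K_s>0$ on $\mathbb R^2$. Hence each level curve $K=h$ is the
graph of an analytic function $s=S(t,h)$.
\item[\rm(iii)] The function
\begin{equation}\label{E13}
M(h)=\int_{-1}^1F\big(t,S(t,h)\big)\,w(t)\,{\rm d}t
\end{equation}
alternates at some points $h_0<\cdots<h_L$, where $L\ge ND/40$.
\end{enumerate}
\end{proposition}

\begin{proof}
For small $\lambda$, the $N$ intervals of $h$ described by \eqref{E6} are
disjoint. By Lemmas \ref{L32} and \ref{L33}, we can fix $\lambda$ so that $J$
changes sign at least $D/40$ times on each of them. Thus $J$ alternates at
some points $h_0<\cdots<h_L$ with $L\ge ND/40$.

Write $V=A/B$, where $A$ and $B$ are coprime real polynomials with
$\deg A\le N$ and $\deg B=N+1$. For $\eta,\beta,\varepsilon>0$ put
$$
E=B^2+\eta^2A^2>0,\qquad
\widetilde V=\frac{AB}E-\frac{\beta^3}{E^3}
=\frac V{1+\eta^2V^2}-\frac{\beta^3}{E^3},
$$
and consider the unfolded Hamiltonian
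\begin{equation}\label{E14}
u^3+\varepsilon^2u+\widetilde V(t).
\end{equation}
It has no singular points, and its level curves are graphs $u=U(t,h)$. Let
$$
\widetilde J(h)=\int_{-1}^1p(t)w(t)U(t,h)\,{\rm d}t .
$$
For fixed $\eta$, as $\beta,\varepsilon\to0$, the function $U$ tends uniformly
on $[-1,1]$ to the real cube root of $h-V/(1+\eta^2V^2)$. Since
$|V/(1+\eta^2V^2)|\le|V|$, dominated convergence shows that the resulting
integral tends to $J(h)$ as $\eta\to0$. We fix first $\eta$, and then $\beta$
and $\varepsilon$, so that $\widetilde J$ alternates at $h_0,\dots,h_L$.

Next we replace $u$ by a new variable $s$, defined by
$$
u=\frac\beta E+EY,\qquad Y=Es-\frac{AB+\varepsilon^2\beta}{3\beta^2}.
$$
Thus $u=E^2s+\sigma(t)$, where $\sigma$ is a rational function without real
poles. We have
$$
u^3+\varepsilon^2u=\frac{\beta^3}{E^3}+\frac{3\beta^2Y+\varepsilon^2\beta}E
+\varepsilon^2EY+3\beta EY^2+E^3Y^3,
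$$
and the second fraction equals $3\beta^2s-AB/E$. All denominators therefore
cancel in \eqref{E14}, which becomes the polynomial
$$
K(t,s)=3\beta^2s+\varepsilon^2EY+3\beta EY^2+E^3Y^3 .
$$
Since $K_s=E^2(3u^2+\varepsilon^2)$, property (ii) holds, and $U=E^2S+\sigma$.
Finally, let
$$
F(t,s)=p(t)E(t)^2s+c_0,\qquad
c_0=\int_{-1}^1p\,\sigma w\,{\rm d}t\Big/\int_{-1}^1w\,{\rm d}t .
$$
Then $M=\widetilde J$, which gives (iii). Property (i) follows because $E$ and
$Y$ have degree at most $2(N+1)$ in $t$, and $\deg p\le2D$.
\end{proof}

\section{The proof of Theorem \ref{T22}}

Let $K$, $F$ and $h_0,\dots,h_L$ be given by Proposition \ref{P34}. We first
close the graphs $s=S(t,h)$ into ovals. In the $(x,v)$-plane, set
\begin{equation}\label{E15}
t=2x^2-1,\qquad s=\frac{x^2+v^2-1}\kappa,\qquad
H_0(x,v)=K\big(t,\ s+\nu xF(t,s)\big),
\end{equation}
where $\kappa>0$ and $\nu$ are small. The parameter $\nu$ is needed only in
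Section 5. In all cases $H_0$ is a polynomial with $\deg_vH_0\le6$.

Choose $s_*$ so that $|S(t,h)|<s_*$ for $|t|\le1$ and $h_0\le h\le h_L$. On
the ring $|s|\le s_*$ we use the coordinates $(\theta,s)$ given by
$$
(x,v)=\sqrt{1+\kappa s}\,(\cos\theta,\sin\theta).
$$
In these coordinates $H_0$ is analytic in $(\theta,s,\kappa,\nu)$ up to and
including $\kappa=0$. It equals $K(\cos2\theta,s)$ when $\kappa=\nu=0$.
Since $K_s>0$, the implicit function theorem shows that, for small $\kappa$
and $\nu$ and for $h_0\le h\le h_L$, the set $H_0=h$ contains an oval
\begin{equation}\label{E16}
\Gamma_h:\ s=S_{\kappa,\nu}(\theta,h),\qquad
S_{0,0}(\theta,h)=S(\cos2\theta,h).
\end{equation}
The function $S_{\kappa,\nu}$ is analytic in all its variables and parameters.
We have $\partial H_0/\partial s>0$ on these ovals, so they belong to one
period annulus. Moreover, the substitution $t=\cos2\theta$ in \eqref{E13}
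gives
\begin{equation}\label{E17}
M(h)=\int_0^{2\pi}\cos^2\theta\;
F\big(\cos2\theta,S(\cos2\theta,h)\big)\,{\rm d}\theta .
\end{equation}

Now take $\nu=0$. Regard $F(t,s)$ as a polynomial in $(x,v)$ by \eqref{E15},
and let
$$
f=\frac\partial{\partial x}\big(x^3F\big)+\frac\partial{\partial v}\big(x^2vF\big).
$$
By Green's formula,
$$
\iint_{\Omega_h}f\,{\rm d}x\,{\rm d}v
=\oint_{\Gamma_h}x^2F\,(x\,{\rm d}v-v\,{\rm d}x)
=\oint_{\Gamma_h}(1+\kappa s)^2\cos^2\theta\;F\,{\rm d}\theta .
$$
By \eqref{E16} and \eqref{E17}, this tends to $M(h)$ as $\kappa\to0$. So it
alternates at $h_0,\dots,h_L$ for small $\kappa$. Both $t$ and $s$ are
quadratic in $x$. Hence Proposition \ref{P34}(i) gives $\deg_vf\le2$, and
Proposition \ref{P21} applies with
$$
d_1=24N+30,\qquad d_2=4D+8N+12 .
$$

Let $m\ge n$, and choose
$$
\ell=\Big\lfloor\frac n{70}\Big\rfloor,\qquad N=\ell^2,\qquad
D=\ell\Big\lfloor\frac m5\Big\rfloor\ge\ell^2 .
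$$
We take $n_0$ so large that $\ell\ge5$ and $\ell^2\ge D_0$ for $n\ge n_0$. Then
$$
\deg H\le31\ell+\frac{30}\ell\le n,\qquad
\deg Q\le\frac{4m}5+11\ell+\frac{12}\ell\le\frac{4m}5+\frac{12n}{70}\le m .
$$
The number of simple zeros is at least
$ND/40=\frac1{40}\ell^3\lfloor m/5\rfloor$. This proves Theorem \ref{T22}.
\qed

\section{The proof of Theorem \ref{T23}}

For $\nu=0$ the Hamiltonian \eqref{E15} is even in $x$, so the integral of $x$
over $\Omega_h$ vanishes identically. We show that, when $\nu$ breaks this
$Z_2$-symmetry, the function $M$ appears as the leading term of that integral.

From \eqref{E16} we obtain
\begin{equation}\label{E18}
\begin{aligned}
\iint_{\Omega_h}x\,{\rm d}x\,{\rm d}v
&=\frac13\int_0^{2\pi}\big(1+\kappa S_{\kappa,\nu}\big)^{3/2}\cos\theta\,{\rm d}\theta\\
&=\frac\kappa2\int_0^{2\pi}S_{0,\nu}(\theta,h)\cos\theta\,{\rm d}\theta+O(\kappa^2).
\end{aligned}
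\end{equation}
Since $K$ is strictly increasing in its second variable, $s=S_{0,\nu}(\theta,h)$
satisfies
$$
s+\nu\cos\theta\,F(\cos2\theta,s)=S(\cos2\theta,h).
$$
Therefore
$$
S_{0,\nu}(\theta,h)=S(\cos2\theta,h)
-\nu\cos\theta\;F\big(\cos2\theta,S(\cos2\theta,h)\big)+O(\nu^2).
$$
The first term has period $\pi$ in $\theta$, so it contributes nothing to
\eqref{E18}. Using \eqref{E17} for the second term, we get
$$
\iint_{\Omega_h}x\,{\rm d}x\,{\rm d}v
=-\frac{\kappa\nu}2\big(M(h)+O(\nu)\big)+O(\kappa^2),
$$
uniformly for $h_0\le h\le h_L$. We fix first a small $\nu>0$, and then a
small $\kappa>0$, so that this integral alternates at $h_0,\dots,h_L$.

The polynomial $s+\nu xF(t,s)$ has degree at most $4D+8N+11$ in $x$. By
Proposition \ref{P34}(i),
$$
\deg_xH_0\le24(N+1)+3(4D+8N+11)=12D+48N+57 .
$$
Take $\ell=\lfloor n/70\rfloor$ and $N=D=\ell^2$, and apply Proposition
\ref{P21} with $f=x$ and $d_1=60\ell^2+57$. Since $\ell\ge5$, we obtain a
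Hamiltonian with
$$
\deg H\le67\ell+\frac{57}\ell\le70\ell\le n .
$$
The Abelian integral of system \eqref{E3} then has at least $ND/40=\ell^4/40$
simple zeros on one period annulus. The statement on limit cycles follows from
the Poincar\'e-Pontryagin theorem. This proves Theorem \ref{T23}. \qed

\section{Conclusion}

We have proved that $Z(n,m)\ge c\,n^3(n+m)$ for large $n$ and all $m\ge2$. The
zeros come from a Hamiltonian with nilpotent cusps. A function with about
$n^2$ poles supplies about $n^2$ scales, and one weight of high degree produces
many zeros at all of these scales simultaneously. In particular, the weak
Hilbert's 16th problem admits no upper bound of order $n^q$ with $q<4$, even
for quadratic perturbations and a single period annulus. We have not
determined the exact order of $Z(n,m)$, and we have made no attempt to optimize
the constants. The following questions remain.

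\begin{enumerate}
\item Is $n^4$ the true order of $Z(n,n)$? In our construction, both the number
of scales and the number of zeros at each scale are limited to the order
$n^2$, so a larger exponent would need a different mechanism.

\item Our Hamiltonians are obtained through a succession of degenerate limits.
How many zeros can occur if $H$ is required to stay away from such limits, for
example if its critical values are well separated?

\item The limit cycles found here are not of small amplitude. Can the number of
limit cycles which bifurcate from one elementary center, of a smooth or a
switching system of degree $n$, grow faster than $n^2$?
\end{enumerate}

\end{document}
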